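\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}.}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\half}{\tfrac12}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Polyhedral surfaces of high genus]{Polyhedral surfaces of high genus from diamond tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The genus of a polyhedral surface with $n$ vertices is at most quadratic in
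$n$. For surfaces embedded in $\R^3$, the best known constructions go back to
McMullen, Schulz, and Wills (1983) and have genus of order $n\log n$. We show
that this is not the maximal order: for every $k\ge2$ there is an embedded
triangulated surface with $6k^2$ vertices and genus $(k-1)^2(2k+1)$. Thus genus
of order $n^{3/2}$ is possible, and every genus $g$ can be realized with
$O(g^{2/3})$ vertices. The surfaces lie in the boundaries of convex
4-polytopes, which are obtained by refining a Q-net along a nearly flat
patchwork. We also show that in $\R^4$ the maximal genus has order $n^2$.
\end{abstract}

\maketitle

\section{Introduction}

A basic theme of discrete geometry is the comparison between combinatorial
objects and their realizations with straight edges and flat faces. For surfaces,
a classical question of this kind asks how many handles can be built from a given
number of vertices. By a \emph{polyhedral surface} in $\R^d$ we mean a finite
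complex of convex polygons, any two of which are disjoint or meet in a common
vertex or edge, whose union is a closed, connected, orientable surface. Let
$g_d(n)$ be the maximal genus of a polyhedral surface in $\R^d$ with at most $n$
vertices. Triangulating the faces and counting edges gives
\begin{equation}
\label{eq:upper}
g_d(n)\le\frac{(n-3)(n-4)}{12},
\end{equation}
and abstract triangulations attain this bound asymptotically \cite{JR}. In
$\R^3$, however, the record has been the bound $g_3(n)=\Omega(n\log n)$ of
McMullen, Schulz, and Wills \cite{MSW}, see Ziegler's survey \cite{Zie08}. As far
as we know, it has remained open whether the order $n\log n$ can be exceeded.

In this article we answer that question by proving
\begin{equation}
\label{eq:main}
g_3(n)\ \ge\ \frac{n^{3/2}}{3\sqrt6}-O(n).
\end{equation}
We do not determine the exact order of $g_3(n)$, which now lies between $n^{3/2}$
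and $n^2$. The construction is explicit, and the material is arranged in the
following way:
\begin{itemize}
\item In Section~\ref{sec:nets} we show that disjoint caps on the product of two
polygons give rise to triangular faces of a convex 4-polytope.
\item In Section~\ref{sec:tilings} we introduce a tiling of the torus by slightly
oblong diamonds and associate with it an abstract triangulated surface.
\item In Section~\ref{sec:patchworks} we refine a coarse net along a
nearly flat patchwork and obtain one cap for each diamond.
\item In Section~\ref{sec:three} we prove the main result,
Theorem~\ref{thm:main}, and deduce \eqref{eq:main}. We also treat surfaces of
prescribed genus and show that the exponent $3/2$ is the limit of the method.
\item In Section~\ref{sec:four} we prove $g_4(n)=\Theta(n^2)$ by a separate,
simpler construction.
\end{itemize}

\paragraph{Surfaces of high genus}
The best known family from \cite{MSW} consists of quadrilateral surfaces with
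$2^r$ vertices and genus $1+(r-4)2^{r-3}$. Ziegler \cite{Zie08} found these
surfaces in Schlegel diagrams of the neighborly cubical 4-polytopes of Joswig and
Ziegler \cite{JZ}. R\"orig and Ziegler \cite{RZ} realized further families by
means of wedge products, again with genus $O(n\log n)$. From these works we adopt
the strategy of placing the surface in the boundary of a 4-polytope, where it is
automatically free of self-intersections.

\paragraph{Supercyclidic patchworks and Q-refinement}
A \emph{Q-net} is a quadrilateral net with planar faces. Bobenko, Huhnen-Venedey,
and R\"orig \cite{BHR} extend Q-nets by patches of \emph{supercyclides}. The
parameter lines of such a patch are conics, and its opposite boundary curves are
perspective from the Laplace points of the underlying quadrilateral. Hence two
conic splines, propagated by perspectivities, generate the whole patchwork.
Moreover, all parameter rectangles of a patch have coplanar corners, so that any
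choice of parameter lines refines the given Q-net to a new Q-net.

A similar refinement appears here for translation nets in $\R^4$, whose Laplace points lie at
infinity. The refined net then lies in the boundary of a convex polytope, and a
$k$-fold refinement multiplies the number of quadrilaterals by $k^2$, but the
number of facets only by $k$. If the patches are nearly flat, one additional
hyperplane cuts about $k$ of the small quadrilaterals inside a patch. This
disproportion produces the high genus. All properties of patchworks that we need
are proved below.

\paragraph{Related constructions}
The closest earlier construction is due to Nevo, Santos, and Wilson \cite{NSW}.
They remove holes in the shape of Aztec diamonds from the join of two paths, fill
each hole using one new vertex, and obtain 4-polytopes with $n$ vertices and
$\Theta(n^{3/2})$ facets that are bipyramids. Up to polarity our caps are holes of
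this kind, and the balance of parameters behind the exponent $3/2$ is theirs. The
same exponent was obtained before by K\'arolyi and Solymosi \cite{KS} for
families of triangles on $n$ points in $\R^3$ that pairwise meet at most in a
common vertex. In order to get a surface, one also has to arrange that the link
of every vertex is a single cycle. We achieve this with diamonds that fill the
whole torus and that fail to be squares by exactly one unit. The checkerboard
pattern of the diamonds is modeled on Lawson's minimal surfaces in the 3-sphere
\cite{Law}.

\section{Product nets and their caps}
\label{sec:nets}

We begin with the mechanism that turns incidences on a Q-net into triangles in
the boundary of a polytope. For standard facts on faces, polarity, and Schlegel
diagrams we refer to \cite{Zie95}. We write $\Z_m=\Z/m\Z$.

\begin{definition}[Product net]
Let $Q\subset\R^2$ be a convex $m$-gon that contains the origin in its interior,
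with edges $E_x$, $x\in\Z_m$, in cyclic order. The \emph{product net} of $Q$ is
the Q-net in $\R^4$ that consists of the $m^2$ rectangles $E_x\times E_y$. Their
union is the torus $\partial Q\times\partial Q$.
\end{definition}

\begin{definition}[System of caps]
\label{def:caps}
A finite family of affine functions $h_\tau:\R^4\to\R$ with $h_\tau(0)>0$ is
called a \emph{system of caps} for $Q$ if the \emph{caps}
\[
\{z\in\partial Q\times\partial Q \mid h_\tau(z)\le0\}
\]
are pairwise disjoint. We say that $\tau$ \emph{cuts} $(x,y)\in\Z_m^2$ if
$h_\tau$ takes both positive and negative values on $E_x\times E_y$.
\end{definition}

Disjointness is required on the torus only. The half-spaces $h_\tau\le0$ may
overlap elsewhere in the polytope $Q\times Q$.

\paragraph{Notation for poles}
An affine function $h$ on $\R^4$ with $h(0)>0$ can be written uniquely as
$h(z)=h(0)(1-\langle v,z\rangle)$, and we call $v\in\R^4$ its \emph{pole}. Let
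$\lambda_x$ be an affine function on $\R^2$ that vanishes on $E_x$ and is positive
at the origin. Given a system of caps, we denote by
\[
a_x,\qquad b_y,\qquad c_\tau
\]
the poles of $(z_1,z_2)\mapsto\lambda_x(z_1)$, of $(z_1,z_2)\mapsto\lambda_y(z_2)$,
and of $h_\tau$, respectively. Let $P$ be the convex hull of all these poles. It
contains the polar polytope of $Q\times Q$ and hence is 4-dimensional.

\begin{lemma}[Cuts yield triangles]
\label{lem:triangles}
If $\tau$ cuts $(x,y)$, then $a_x,b_y,c_\tau$ are linearly independent and lie on
a hyperplane that has all the other poles strictly on one side. In particular,
$\conv\{a_x,b_y,c_\tau\}$ is a triangular face of $P$.
\end{lemma}

\begin{proof}
Since $h_\tau$ changes its sign on $E_x\times E_y$, it vanishes at a point
$z=(z_1,z_2)$ in the relative interior of this rectangle. We have
$\lambda_x(z_1)=\lambda_y(z_2)=0$, while $\lambda_{x'}(z_1)>0$ for $x'\ne x$ and
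$\lambda_{y'}(z_2)>0$ for $y'\ne y$. As $z$ lies in the cap of $\tau$, we also
have $h_{\tau'}(z)>0$ for $\tau'\neq\tau$. Thus every pole $v$ satisfies
$\langle v,z\rangle\le1$, with equality precisely for $a_x$, $b_y$, and $c_\tau$.

The vectors $a_x\in\R^2\times\{0\}$ and $b_y\in\{0\}\times\R^2$ are non-zero and
orthogonal to the rectangle $E_x\times E_y$. The vector $c_\tau$ is not orthogonal
to it, because $h_\tau$ is not constant there. Hence the three vectors are
linearly independent.
\end{proof}

\section{Diamond tilings and their surfaces}
\label{sec:tilings}

We now describe the combinatorics of our surfaces. Here and in the next two
sections we fix integers $k,\ell\ge2$ and put $m=2k\ell$. The circles $s=x$ and
$t=y$, $x,y\in\Z_m$, of the torus $(\R/m\Z)^2$ with coordinates $(s,t)$ are called
\emph{columns} and \emph{rows}.

\begin{definition}[Diamond tiling]
For integers $i\equiv j\pmod2$, the \emph{tile} with center $(ik,jk)$ is the
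rectangle
\[
\tau_{ij}=(ik,jk)+\{(s,t)\in\R^2 \mid |s-t|\le k,\ |s+t|\le k+(-1)^i\}.
\]
If $i$ is even, the tile is called \emph{large} and has \emph{order} $p=k$. If
$i$ is odd, it is called \emph{small} and has order $p=k-1$. The points of $\Z^2$
on the boundary of a tile are its \emph{marked points}, cf.
Fig.~\ref{fig:tiles}.
\end{definition}

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[scale=.52]
\draw[gray!25] (-4,-4) grid (6,6);
\draw[thick] (3.5,.5)--(.5,3.5)--(-3.5,-.5)--(-.5,-3.5)--cycle;
\draw[thick] (5.5,2.5)--(2.5,5.5)--(.5,3.5)--(3.5,.5)--cycle;
\draw[blue,thick] (0,3)--(1,3)--(1,-2)--(-2,-2)--(-2,1)--(3,1)--(3,0)--(-3,0)
 --(-3,-1)--(2,-1)--(2,2)--(-1,2)--(-1,-3)--(0,-3)--cycle;
\draw[red,thick] (3,5)--(2,5)--(2,2)--(5,2)--(5,3)--(1,3)--(1,4)--(4,4)
 --(4,1)--(3,1)--cycle;
\foreach \x/\y in {0/3,1/3,1/-2,-2/-2,-2/1,3/1,3/0,-3/0,-3/-1,2/-1,2/2,-1/2,-1/-3,0/-3,3/5,2/5,5/2,5/3,1/4,4/4,4/1}
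 \fill (\x,\y) circle (.12);
\end{tikzpicture}
\end{center}
\caption{A large and a small tile for $k=3$. In each tile, the rows and columns
connect the marked points to a single closed path.}
\label{fig:tiles}
\end{figure}

\begin{lemma}[Properties of the diamond tiling]
\label{lem:tiling}
\hfill
\begin{enumerate}[(i)]
\item The tiles cover the plane and have disjoint interiors. They induce a tiling
of $(\R/m\Z)^2$ by $\ell^2$ large and $\ell^2$ small tiles, each of which is
embedded.
\item On the torus, every marked point lies on exactly two tiles. A row or column
that meets a tile does so in a single segment, and it meets the boundary of the
tile in exactly two points, both marked.
\item Relative to its center, a small tile has the set of marked points
\[
Z_p=\{(x,y)\in\Z^2 \mid xy\ge0,\ |x|+|y|=p\}\ \cup\
\{(x,y)\in\Z^2 \mid xy<0,\ |x|+|y|=p+1\},
\]
where $p$ is its order. For a large tile of order $p$ one obtains the image of
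$Z_p$ under $(x,y)\mapsto(-x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The tiles with $i-j=2d$ lie in the strip $|s-t-2dk|\le k$, and these strips
tile the plane. Along each strip, large and small tiles alternate, and the values
of $s+t$ at consecutive centers differ by $2k=(k+1)+(k-1)$. So the tiles fill the
strip without overlap. The tiling is invariant under $m\Z^2$, and its tiles on the
torus are indexed by the pairs $(i,j)\in\Z_{2\ell}^2$ of equal parity. Each tile
is contained in an axis-parallel square of side length $2k+1<m$ and is therefore
embedded.

(ii) At a corner of a tile, $s+t$ and $s-t$ are integers of different parity, so
that $s,t\in\Z+\half$. Hence no row or column passes through a corner. In
particular, a marked point lies in the relative interior of a side of every tile
that contains it, and there are exactly two such tiles. The sides lie on lines
$s\pm t=\mathrm{const}\in\Z$, which cross rows and columns at lattice points. The
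second statement now follows from the convexity of the tiles and the bound on
their size in (i).

(iii) After translation, a small tile is given by $|s+t|\le p$ and $|s-t|\le p+1$,
and a large tile is the mirror image of such a rectangle. If $xy\ge0$, then
$|x|+|y|=|x+y|\ge|x-y|$, so $(x,y)$ is on the boundary if and only if $|x|+|y|=p$.
If $xy<0$, then $|x|+|y|=|x-y|\ge|x+y|+2$, so $(x,y)$ is on the boundary if and
only if $|x|+|y|=p+1$.
\end{proof}

\begin{definition}[Diamond surface]
The abstract simplicial complex $M_{k,\ell}$ has one vertex $a_x$ for each column,
one vertex $b_y$ for each row, and one vertex $c_\tau$ for each tile of the torus
$(\R/m\Z)^2$. It is generated by the triangles
\[
\{a_x,b_y,c_\tau\},\qquad (x,y)\text{ a marked point of }\tau.
\]
\end{definition}

\begin{proposition}
\label{prop:surface}
The complex $M_{k,\ell}$ is a closed connected surface with $4k\ell+2\ell^2$
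vertices, $12k\ell^2$ edges, and $8k\ell^2$ triangles.
\end{proposition}

\begin{proof}
To see that $M_{k,\ell}$ is a closed surface, we show that every vertex link is a
single cycle.

Consider the row $y$. By Lemma~\ref{lem:tiling}~(ii), its marked points
$(x_1,y),\dots,(x_d,y)$, taken in cyclic order, divide it into $d\ge2$ segments
that belong to pairwise distinct tiles $\tau_1,\dots,\tau_d$. Hence the link of
$b_y$ is the cycle
\[
a_{x_1},\ c_{\tau_1},\ a_{x_2},\ c_{\tau_2},\ \dots,\ a_{x_d},\ c_{\tau_d}.
\]
The same argument applies to the vertices $a_x$.

Now let $\tau$ be a tile of order $p$. By Lemma~\ref{lem:tiling}~(iii), the link of
$c_\tau$ is isomorphic to the bipartite graph with vertices $a_x,b_y$, where
$|x|,|y|\le p$, and edges $\{a_x,b_y\}$ for $(x,y)\in Z_p$. By
Lemma~\ref{lem:tiling}~(ii), all its vertices have degree two. If $x\ne0$, then
$a_x$ is adjacent to a vertex $b_y$ with $|y|=p+1-|x|$, which in turn is adjacent
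to a vertex $a_{x'}$ with
\[
|x'|=p-|y|=|x|-1.
\]
By induction every $a_x$ is connected to $a_0$, and therefore so is every $b_y$.
Thus the link is a single cycle. Its length is $4p+2$.

For any row $y$, the point $(0,y)$ lies in some tile $\tau$, and $c_\tau$ is then
adjacent to both $a_0$ and $b_y$. Since each triangle contains some $b_y$, the
surface is connected. It has $2m+2\ell^2$ vertices and
$\ell^2(4k+2)+\ell^2(4k-2)=8k\ell^2$ triangles, and consequently $12k\ell^2$ edges.
\end{proof}

\begin{remark}
For a square tile $|s|+|t|\le p$, any four boundary lattice points $(\pm x,\pm y)$
with $xy\ne0$ would form a component of the link, and the vertex $c_\tau$ would
be singular. The defect of one unit joins these components. This is an instance of
the classical fact that a diagonal billiard path in a rectangle with coprime
integer sides, started at the midpoint of a unit segment of the boundary, visits
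all such midpoints.
\end{remark}

\section{Nearly flat patchworks}
\label{sec:patchworks}

In view of Lemma~\ref{lem:triangles}, we look for a system of caps in which every
tile cuts all its marked points. On the product net of a regular polygon, small
caps are approximately ellipses, and these do not tile. We obtain diamonds by
refining a coarse net along nearly flat patches.

\paragraph{The coarse net}
Let $Q_0$ be a regular $4\ell$-gon centered at the origin, with sides $S_j$,
$j\in\Z_{4\ell}$, in cyclic order. Let $\gamma_0:\R/m\Z\to\partial Q_0$ be the
homeomorphism that, for each $i\in\Z_{2\ell}$, maps
\[
[ik-\half,\ ik+\half]\ \text{ affinely onto } S_{2i},
\qquad
[ik+\half,\ (i+1)k-\half]\ \text{ affinely onto } S_{2i+1}.
\]
Let $f_i$ be the affine function on $\R^2$ that vanishes on $S_{2i}$ and takes the
value $k-1$ at the far endpoints of the two adjacent sides. With $\theta=\pi/(2\ell)$,
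the increase of $f_i$ along $S_{2i+j}$, $1\le j\le2\ell$, equals
$(k-1)\sin(j\theta)/\sin\theta\ge0$. For $j=2$ this is
\[
u=2(k-1)\cos\theta\ge\sqrt2>1.
\]
By symmetry, there is thus a non-decreasing function $\phi$ on $[0,m/2]$ such that
$f_i(\gamma_0(ik+s))=\phi(|s|)$ for all $i$ and $|s|\le m/2$, and
\begin{equation}
\label{eq:phi}
\phi(s)=
\begin{cases}
0, & 0\le s\le\half,\\
s-\half, & \half\le s\le k-\half,\\
k-1+u\,(s-k+\half), & k-\half\le s\le k+\half.
\end{cases}
\end{equation}
In particular,
\begin{equation}
\label{eq:phi_bound}
\phi(s)\ge s-\half\qquad\text{for }0\le s\le k+\half.
\end{equation}

\paragraph{The patchwork and its Q-refinement}
Let $\nu_i$ be the outer unit normal of $S_{2i+1}$. For $\epsilon>0$ we replace
this side by the parabolic arc
\[
\alpha_\epsilon(s)=\gamma_0(s)+\epsilon\,(s-ik-\half)\bigl((i+1)k-\half-s\bigr)\,\nu_i,
\qquad ik+\half\le s\le(i+1)k-\half,
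\]
and we put $\alpha_\epsilon=\gamma_0$ on the remaining intervals. The map
$(s,t)\mapsto(\alpha_\epsilon(s),\alpha_\epsilon(t))$ extends the product net of
$Q_0$ by translation patches whose parameter lines are conic arcs or segments. It
is an analogue in $\R^4$ of the continuous supercyclidic patchworks of \cite{BHR}.
Its parameter lines at $s,t\in\Z+\half$ induce a Q-refinement of the coarse net,
namely the product net of the polygon $Q_\epsilon$ with edges
\[
E_x=[\alpha_\epsilon(x-\half),\ \alpha_\epsilon(x+\half)],\qquad x\in\Z_m.
\]
For small $\epsilon>0$ this is a convex $m$-gon with the origin in its interior.
Indeed, its angles at the vertices of $Q_0$ are close to those of $Q_0$, and at
all other vertices it turns in the same direction because the arcs bulge outwards.

\begin{proposition}[Caps adapted to the diamond tiling]
\label{prop:caps}
For each tile $\tau=\tau_{ij}$ of the torus, with order $p$, let
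\[
h_\tau(z_1,z_2)=f_i(z_1)+f_j(z_2)-\left(p-\tfrac23\right).
\]
If $\epsilon>0$ is small enough, these functions form a system of caps for
$Q_\epsilon$, and every tile cuts all of its marked points.
\end{proposition}

\begin{proof}
Since $Q_0$ is centrally symmetric and the minimum of $f_i$ on $Q_0$ is zero, we
have $2f_i(0)=\max_{Q_0}f_i\ge\phi(k+\half)\ge k$. As $p\le k$, this gives
$h_\tau(0)>0$.

Let $\gamma_\epsilon:\R/m\Z\to\partial Q_\epsilon$ be the piecewise affine
interpolation of $\alpha_\epsilon$ at the half-integers, and put
$H_\tau^\epsilon(s,t)=h_\tau(\gamma_\epsilon(s),\gamma_\epsilon(t))$. We have to
verify the following two statements.
\begin{enumerate}[(a)]
\item For $\tau\ne\tau'$, the function $\max(H^\epsilon_\tau,H^\epsilon_{\tau'})$ is
positive on $(\R/m\Z)^2$.
\item If $(x,y)$ is a marked point of $\tau$, then $H^\epsilon_\tau$ takes both
signs on the square $[x-\half,x+\half]\times[y-\half,y+\half]$.
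\end{enumerate}
The torus is compact, there are finitely many tiles, and
$\gamma_\epsilon\to\gamma_0$ uniformly as $\epsilon\to0$. So it suffices to prove
(a) and (b) for $\epsilon=0$.

\emph{Proof of (a):}
By \eqref{eq:phi_bound} we have $\phi(k)>p-\frac23$. Since $\phi$ is
non-decreasing, the set where $H^0_{\tau_{ij}}\le0$ is therefore the image in the
torus of
\[
D_{ij}=\bigl\{(s,t)\in\R^2 \bigm| |s-ik|<k,\ |t-jk|<k,\
\phi(|s-ik|)+\phi(|t-jk|)\le p-\tfrac23\bigr\}.
\]
It is enough to show that the sets $D_{ij}$, for all integers $i\equiv j\pmod2$,
are pairwise disjoint. Suppose that $(s,t)\in D_{ij}\cap D_{i'j'}$ with
$(i,j)\ne(i',j')$. Then $|i-i'|\le1$ and $|j-j'|\le1$, and by parity both
differences are equal to one. So one of the two tiles is large and the other is
small. We add the two defining inequalities and use \eqref{eq:phi_bound} to obtain
\[
2k-\tfrac73\ \ge\ |s-ik|+|s-i'k|+|t-jk|+|t-j'k|-2\ \ge\ 2k-2,
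\]
which is a contradiction.

\emph{Proof of (b):}
Take coordinates relative to the center of $\tau$. By Lemma~\ref{lem:tiling}~(iii)
we have $|x|,|y|\le p\le k$, and $d=|x|+|y|$ satisfies either $d=p$, or $d=p+1$ and
$xy\ne0$. According to \eqref{eq:phi}, the range of $\phi(|s|)$ for
$s\in[x-\half,x+\half]$ is $\{0\}$ if $x=0$, and it contains $[|x|-1,|x|]$
otherwise. Hence the range of $\phi(|s|)+\phi(|t|)$ on the square contains
$[d-1,d]$, and it contains $[d-2,d]$ if $xy\ne0$. In both cases it contains
$[p-1,p]$. Thus $H^0_\tau$ takes the values $-\frac13$ and $\frac23$ on the square.
\end{proof}

\section{Surfaces of high genus in 3-space}
\label{sec:three}

Combining the preceding three sections, we arrive at the main result.

\begin{theorem}[Realization of diamond surfaces]
\label{thm:main}
For all $k,\ell\ge2$, the surface $M_{k,\ell}$ is isomorphic to a subcomplex of the
boundary of a simplicial convex 4-polytope. It can be realized as a polyhedral
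surface in $\R^3$ with
\[
n=4k\ell+2\ell^2\ \text{ vertices}\qquad\text{and genus}\qquad
g=(\ell-1)(2k\ell-\ell-1).
\]
\end{theorem}

\begin{proof}
Take the system of caps from Proposition~\ref{prop:caps} and send each vertex of
$M_{k,\ell}$ to the pole of the same name. By Lemma~\ref{lem:triangles}, the
vertices of any triangle of $M_{k,\ell}$ are sent to three affinely independent
points on a hyperplane that has all other poles strictly on one side. As every
vertex belongs to a triangle, the poles are pairwise distinct, and $M_{k,\ell}$
becomes a subcomplex of the boundary of $P$. Such hyperplanes continue to exist
after a small perturbation of the poles. So we may assume that the poles are in
general position, and then $P$ is simplicial.

A Schlegel diagram of $P$ realizes the 2-skeleton of $P$, and hence $M_{k,\ell}$,
as a geometric simplicial complex in $\R^3$. By Proposition~\ref{prop:surface} this
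is a closed connected surface, and being embedded in $\R^3$ it is orientable. Its
genus is determined by
\[
2-2g=4k\ell+2\ell^2-12k\ell^2+8k\ell^2. \qedhere
\]
\end{proof}

For $\ell=k$ we obtain a surface with $6k^2$ vertices and genus
\[
G_k=(k-1)^2(2k+1)=2k^3-3k^2+1.
\]
The choice $k=\lfloor\sqrt{n/6}\rfloor$ gives the following

\begin{corollary}
\label{cor:genus}
The maximal genus of a polyhedral surface in $\R^3$ with at most $n$ vertices
satisfies $g_3(n)\ge n^{3/2}/(3\sqrt6)-O(n)$.
\end{corollary}

\paragraph{A surface with more handles than vertices}
The improvement is visible already for moderate $n$. The surface $M_{6,4}$ has
$128$ vertices and genus $129$. In the quadrilateral family of \cite{MSW}
mentioned in the introduction, $128$ vertices give genus $49$, and the genus first
exceeds the number of vertices for $n=4096$.

\paragraph{Surfaces of prescribed genus}
The gaps between the numbers $G_k$ can be filled by connected sums, without
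changing the leading term.

\begin{corollary}
\label{cor:every_genus}
For every $g\ge1$ there is a triangulated polyhedral surface of genus $g$ in $\R^3$
with at most $3\sqrt[3]{2}\,g^{2/3}+O(g^{4/9})$ vertices.
\end{corollary}

\begin{proof}
Let $N(g)$ be the minimal number of vertices of a triangulated polyhedral surface
of genus $g$ in $\R^3$, and let $S$ be such a surface with $N(g)$ vertices. Over
a triangle $\Delta$ of $S$ we erect a tetrahedron $T$ whose apex is so close to the
barycenter of $\Delta$ that $T\cap S=\Delta$. Now realize $M_{k,k}$ in a Schlegel
diagram that is based on a facet containing a triangle of $M_{k,k}$. This facet is
a tetrahedron, and we map it affinely onto $T$ so that the triangle is sent to
$\Delta$. The two surfaces then intersect exactly in $\Delta$. Removing the
relative interior of $\Delta$ from their union yields their connected sum, whence
\begin{equation}
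\label{eq:sum}
N(g+G_k)\le N(g)+6k^2-3\qquad\text{for all }g\ge0,\ k\ge2.
\end{equation}
Repeated use of the case $k=2$ shows $N(g)=O(g+1)$.

Given $g\ge G_2=5$, let $k$ be maximal with $G_k\le g$. Then $2(k-1)^3\le g$ and
$g-G_k<G_{k+1}-G_k<6k^2$. By \eqref{eq:sum},
\[
N(g)\le6(g/2)^{2/3}+O(g^{1/3})+N(g-G_k),\qquad\text{where } g-G_k=O(g^{2/3}).
\]
The linear bound for the last term gives $N(g)=O(g^{2/3})$. Applying this improved
bound to the last term gives the claim.
\end{proof}

\paragraph{Limits of the construction}
No other choice of the polygon or of the caps leads to a better exponent.

\begin{proposition}
\label{prop:limit}
Consider a system of $q$ caps for a convex $m$-gon, with $n=2m+q$ poles. Let
$\mathcal T$ be a family of triangles $\{a_x,b_y,c_\tau\}$, where $\tau$ cuts
$(x,y)$, such that no edge lies in more than two of them. Then
$|\mathcal T|\le12m\sqrt q\le12\,(n/3)^{3/2}$.
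\end{proposition}

\begin{proof}
Let $d_\tau$ be the number of triangles of $\mathcal T$ that contain $c_\tau$, and
suppose that $d_\tau>0$. Write $h_\tau(z_1,z_2)=h'(z_1)+h''(z_2)$ and put
$\mu'_x=\min_{E_x}h'$ and $\mu''_y=\min_{E_y}h''$. Number the $d_\tau$ triangles
once by increasing $\mu'_x$ and once by increasing $\mu''_y$. Some triangle
$\{a_{x_0},b_{y_0},c_\tau\}$ has a number of at least $d_\tau/3$ in both lists. Each
$a_x$ and each $b_y$ occurs in at most two of the $d_\tau$ triangles. So there are
at least $d_\tau/6$ indices $x$ with $\mu'_x\le\mu'_{x_0}$ and at least $d_\tau/6$
indices $y$ with $\mu''_y\le\mu''_{y_0}$.

Since $\mu'_{x_0}+\mu''_{y_0}<0$, it follows that at least $d_\tau^2/36$ rectangles
of the product net have a corner in the cap of $\tau$. The caps are disjoint, so
each rectangle is counted for at most four of them. Hence
$\sum_\tau d_\tau^2\le144m^2$. The Cauchy--Schwarz inequality gives the first
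bound, and $m^2q\le(n/3)^3$ gives the second.
\end{proof}

\begin{remark}
In a triangulated surface one can greedily choose a quarter of the triangles so
that no two of them share an edge. Therefore, an exponent larger than $3/2$ in
Corollary~\ref{cor:genus}, obtained by any method, would also improve the bound of
K\'arolyi and Solymosi \cite{KS}.
\end{remark}

\section{Surfaces of high genus in 4-space}
\label{sec:four}

In the surfaces $M_{k,\ell}$, only a small fraction of the pairs $\{a_x,b_y\}$ are
edges, because the interiors of the tiles contain no marked points. In $\R^4$ this
loss can be avoided. We place all three families of vertices on lines and use a
piece of the classical triangular embedding of the complete tripartite graph
$K_{q,q,q}$ \cite{RY}.

\begin{theorem}[Quadratic genus in $\R^4$]
\label{thm:four}
For every $q\ge2$ there is a polyhedral surface in $\R^4$ with $6q$ vertices and
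genus $(q-1)(q-2)/2$. Consequently, $g_4(n)=\Theta(n^2)$.
\end{theorem}

\begin{proof}
Let $e_1,e_2,e_3\in\R^2$ be the vertices of a triangle with $e_1+e_2+e_3=0$, and put
\[
v^r_i=(e_r,\ i\,e_r)\in\R^4,\qquad r=1,2,3,\quad 0\le i\le q-1.
\]
Let $L$ be the complex generated by the triangles $\{v^1_{i_1},v^2_{i_2},v^3_{i_3}\}$
with $i_1+i_2+i_3\in\{q-2,q-1\}$. With $d=q-1-i$, the link of $v^1_i$ is the path
\[
v^3_d,\ v^2_0,\ v^3_{d-1},\ v^2_1,\ \dots,\ v^3_0,\ v^2_d,
\]
and the other links are analogous. So $L$ is a surface with boundary. It is
connected, since $v^2_0$ is adjacent to every $v^1_i$. Triangles with a common edge
have different index sums. Hence we can orient $L$ by the order $(1,2,3)$ for one
sum and by the opposite order for the other. There are $3q$ vertices, $3q(q+1)/2$
edges, and $q^2$ triangles, so that $\chi(L)=q(3-q)/2$.

Next we show that $L$ is embedded. The point with barycentric coordinates
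$(\beta_1,\beta_2,\beta_3)$ in the triangle with indices $(i_1,i_2,i_3)$ is
\[
\Bigl(\sum_r\beta_re_r,\ \sum_r\beta_ri_re_r\Bigr),
\]
and its first component determines the $\beta_r$. If this point also lies in the
triangle with indices $(j_1,j_2,j_3)$, then $\sum_r\beta_r(i_r-j_r)e_r=0$, so the
three numbers $\beta_r(i_r-j_r)$ are equal. If they were non-zero, the three
differences $i_r-j_r$ would have the same sign, and the two index sums would differ
by at least three. Hence $i_r=j_r$ whenever $\beta_r>0$, which means that the point
lies in a common face of the two triangles.

It remains to close the surface. Let $W$ be the convex hull of all the points
$v^r_i$, which is a 4-polytope. The projection to the first factor maps $W$ onto
$\conv\{e_1,e_2,e_3\}$. Every edge of $L$ lies in one of the three faces of $W$
that are the preimages of the sides of this triangle. Since $W$ has at least five
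facets, it has a facet $F$ different from these three faces. The double
\[
\bigl(L\times\{0,1\}\bigr)\ \cup\ \bigl(\partial L\times[0,1]\bigr)
\]
is a closed, connected, orientable surface made of triangles and rectangles. It
has $6q$ vertices and Euler characteristic $q(3-q)$, and thus genus $(q-1)(q-2)/2$.
Each of its cells lies in a facet of the 5-polytope $W\times[0,1]$ other than
$F\times[0,1]$. The Schlegel projection to $F\times[0,1]$ is injective on the union
of those facets and projective on each of them. So it maps the double to a
polyhedral surface in $\R^4$. The upper bound on $g_4(n)$ is \eqref{eq:upper}.
\end{proof}

Thus the order of $g_d(n)$ is quadratic for all $d\ge4$. For $d=3$,
Corollary~\ref{cor:genus} rules out the order $n\log n$ of the known examples, and
Proposition~\ref{prop:limit} shows that a further improvement needs a different
construction. We do not know whether $g_3(n)=O(n^{3/2})$, or even whether
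$g_3(n)=o(n^2)$.

\end{document}
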